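# Stability of an interface in a randomly perturbed periodic potential at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study real-valued interfaces over $\mathbb Z^d$ in a periodic potential perturbed by quenched disorder. For $d\ge3$ we prove that weak disorder leaves the interface localized at every temperature, however shallow the periodic potential is. Külske proved localization for a potential composed of Gaussian wells, at low temperature and for bounded disorder. We remove both restrictions. The result also covers the sine-Gordon potential and the integer-valued Gaussian free field, where it settles the high-temperature, weak-disorder case left open by Dario, Harel and Peled. The proof couples the interface to one without disorder and runs a Peierls argument on the difference of the two.

## I. Introduction

A periodic potential pins an elastic interface to a plane, and impurities tend to roughen it. In base dimension $d\ge3$ weak impurities are expected to lose this competition at every temperature (see e.g. [EN]). We prove this for a class of periodic potentials.

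As far as we know, all earlier proofs need low temperature. Bovier and Külske [BoK] treated an integer-valued model by renormalization. Külske [K] deduced stability for continuous heights in a potential made of deep Gaussian wells. Later, Ding and Zhuang [DZ] found a Peierls argument that moves the disorder together with the spins. Bassan, Gilboa and Peled [BGP] adapted it to ground states of disordered interfaces. Dario, Harel and Peled [DHP, Theorem 5] proved localization of the integer-valued Gaussian free field in a weak random field at low temperature, and left high temperature open. The closest non-perturbative result is that of Ding, Liu and Xia [DLX] for the random field Ising model at all $T<T_c$. It relies on coarse graining and mixing theorems for the random cluster model, which we do not have here.

We now define the model. A box is a finite product of intervals of $\mathbb Z$. For a box $\Lambda$ and $\phi\in\mathbb R^\Lambda$, extended by zero to $\mathbb Z^d$, put
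$$H^\omega_\Lambda(\phi)=\frac\beta2\sum_e(\nabla_e\phi)^2+\sum_{x\in\Lambda}\big[V(\phi_x)+U_x(\phi_x)+\xi_x\phi_x\big].\tag{1.1}$$
The first sum runs over nearest-neighbour edges, and $\omega=(U_x,\xi_x)_x$ is the disorder. Let $\mu^\omega_\Lambda$ be the probability measure with density proportional to $e^{-H^\omega_\Lambda}$, and let $\mu^0_\Lambda$ be the same measure with $U=\xi=0$. We make two assumptions.

**(P)** The function $g=e^{-V}$ is continuous, positive and of period $1$. The kernel $(u,v)\mapsto g(u+v)g(u-v)$ is positive semidefinite, and
$$z:=\int_0^1g(t)\cos(2\pi t)\,dt\Big/\int_0^1g(t)\,dt>0.$$

**(D)** The $U_x$ are i.i.d. jointly measurable, locally bounded random functions, and $U_x(\cdot+1)$ has the law of $U_x$. The $\xi_x$ are i.i.d., centred and independent of the $U_x$. Moreover
$$\sup_t\mathbb E\,e^{|U_x(t)|/\sigma}\le2,\qquad \mathbb E\,e^{\xi_x^2/\sigma^2}\le2.$$

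Assumption (P) holds for $V=-a\cos2\pi t$ with any $a>0$, since the kernel is $\exp(2a\cos2\pi u\cos2\pi v)$. It also holds for $g_a(t)=\sum_{l\in\mathbb Z}e^{-a(t-l)^2/2}$. In that case $z=e^{-2\pi^2/a}$ and the kernel is $g_{2a}(u)g_{2a}(v)+g_{2a}(u+\frac12)g_{2a}(v+\frac12)$. No independence in the height direction is assumed in (D), so small periodic perturbations of these potentials are included.

Write $\Lambda_N=[-N,N]^d\cap\mathbb Z^d$ and $\bar\mu_N^\omega=|\Lambda_N|^{-1}\sum_{y\in\Lambda_N}\mu^\omega_{\Lambda_{2N}+y}$. Let $v_0=\sup_\Lambda\mu^0_\Lambda(\phi_0^2)$ be the roughness without disorder. It is finite by (2.2) below.

**Theorem 1:** *Let $d\ge3$, $\beta>0$ and $z_0>0$. There are $\sigma_0,c,C>0$, depending only on $d,\beta,z_0$, such that the following holds under (P) and (D) whenever $z\ge z_0$ and $\sigma\le\sigma_0$.*

*(a) For every box $\Lambda$, every site $x$ and every $t\ge0$,*
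$$\mathbb E\,\mu^\omega_\Lambda(|\phi_x|\ge t)\le Ce^{-c\sqrt t}.\tag{1.2}$$

*(b) There is a non-random sequence $N_j$ such that $J^{-1}\sum_{j\le J}\bar\mu^\omega_{N_j}$ converges weakly, for almost every $\omega$, to a translation-covariant infinite volume Gibbs measure $\mu^\omega$. It satisfies (1.2) and, with $\kappa=1/(24(d+3))$,*
$$|\mathbb E\,\mu^\omega(\phi_0)|\le C\sigma^\kappa,\qquad \mathbb E\,\mu^\omega(\phi_0^2)\le v_0+C\sigma^\kappa.\tag{1.3}$$

The model of [K] has heights $m_x=m^*\phi_x$, gradient energy $\frac q2\sum_e(\nabla_em)^2$ and potential
$$-\log\sum_{l\in\mathbb Z}\exp\Big(-\tfrac12\big(m_x-m^*(l+d_x(l))\big)^2+\eta_x(l)\Big).\tag{1.4}$$

**Corollary 1:** *Let $d\ge3$, and let $q>0$ and $m^*>0$ be arbitrary. Suppose the sequences $(\eta_x(l),d_x(l))_l$ are stationary in $l$ and i.i.d. in $x$, with $\mathbb E\exp((|\eta_x(0)|+d_x(0)^2)/\varepsilon)\le2$. If $\varepsilon\le\varepsilon_0(d,q,m^*)$, then Theorem 1 applies to (1.4) with $\sigma=C(m^*)\sqrt\varepsilon$.*

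In [K] one needs $q$ small, $q(m^*)^2$ large, and $\eta,d$ uniformly small. The Gaussian tail conditions of [K] alone imply our hypothesis.

**Corollary 2:** *Let $d\ge3$ and $\beta>0$. Consider integer heights with energy $\frac\beta2\sum_e(\nabla_e\phi)^2+\sum_x[\eta_x(\phi_x)+\xi_x\phi_x]$, where $U_x(t)=\eta_x(\lfloor t+\frac12\rfloor)$ and $\xi_x$ satisfy (D). If $\sigma\le\sigma_0(d,\beta)$, then (1.2) holds and a translation-covariant Gibbs measure satisfying (1.2) exists.*

**Remark:** An arbitrarily weak random field delocalizes the integer-valued model in $d\le2$, and the model with $V=0$ in $d\le4$ [DHP, Theorems 4 and 2]. So the restriction to $d\ge3$ and the periodic potential are both needed.

Some features of [K] are not recovered. In its low-temperature regime, [K] has thresholds uniform in $q$ and $m^*$, an error term smaller than any power of the disorder strength, and convergence along a non-random sequence of cubes without averaging. We have not proved convergence without averaging at all temperatures, nor uniqueness of the state in (b).

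The method is as follows. At high temperature the level sets of $\phi$ are not sparse, so they cannot serve as contours. Instead we couple $\phi\sim\mu_\Lambda^\omega$ with $\phi'\sim\mu^0_\Lambda$ and study $\psi=\phi-\phi'$. Contours are the regions where $\psi$ is far from an integer constant.

On a contour we transfer a random half of the unit layers of $\psi$ from $\phi$ to $\phi'$. This conserves the periodic energy exactly and does not lose entropy. It either lowers the gradient energy or creates a large deviation of the interface without disorder, which correlation inequalities control. The transfer must stop somewhere. Stopping in a cube of side $\ell$ where $\psi$ deviates on a volume fraction $\rho$ costs about $\rho\ell^{d-1}$. By isoperimetry a contour cube gains about $\rho^{(d-1)/d}\ell^{d-1}$, which is much more. Inside the contour the disorder is shifted, as in [DZ].

Exchanging parts of two surfaces is inspired by Sheffield's cluster swapping [Sh]. Averaging over the position of a cut is familiar from the Wulff construction [BIV]. The outcome is the following statement, where $\mathbf P$ is the joint law of $(\omega,\phi,\phi')$.

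**Theorem 2:** *Let $d\ge3$, and assume (P) with $z\ge z_0$ and (D). There are $\ell_0$ and $C$, depending only on $d,\beta,z_0$, and for every box a coupling of $\mu^\omega_\Lambda$ and $\mu^0_\Lambda$, with the following property. If $\ell\ge\ell_0$ is a power of $8$ and $\sigma\le\ell^{-d-3}$, then for every cube $Q$ of side $\ell$ and every integer $n\ge1$,*
$$\mathbf P\Big(\max_Q\psi^2>\ell^{d+4}n\Big)\le Ce^{-\ell n^{1/4}},\qquad \mathbf P\Big(\ell^{-d}\sum_Q|\psi|>\ell^{-1/8}\Big)\le Ce^{-\ell}.\tag{1.5}$$

Chapter II treats the interface without disorder. Chapter III constructs the coupling, and Chapter IV defines the contours and computes the gain. Chapter V estimates the effect of shifting the disorder. The theorems and corollaries are proved in Chapter VI.

Constants $c,C$ depend only on $d,\beta,z_0$. For $b$ a power of $2$, a *$b$-cube* is a translate of $\{0,\dots,b-1\}^d$ by $b\mathbb Z^d$. We write $\bar f_B$ for the mean of $f$ on $B$, $\|\nabla f\|_{p,B}$ for the norm over the edges inside $B$, and $\langle t\rangle=\operatorname{dist}(t,\mathbb Z)$. We use the discrete Poincaré inequality $\sum_B(f-\bar f_B)^2\le Cb^2\|\nabla f\|^2_{2,B}$ on cubes of side $b$. We also use the functional form of the edge-isoperimetric inequality in a cube [BL]:
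$$\|h\|_{d/(d-1)}\le C\|\nabla h\|_1\quad\text{if $0$ is a median of $h$.}\tag{1.6}$$

## II. Rigidity of the interface without disorder

For a $b$-cube $B$ put
$$X_B(f)=\langle\bar f_B\rangle^2+\sum_{B'\sim B}(\bar f_B-\bar f_{B'})^2,$$
where the sum runs over the $2d$ adjacent $b$-cubes. Note that $X_B(f\pm f')\le2X_B(f)+2X_B(f')$.

**Proposition 1:** *There are $c_0,C>0$ such that, for every $b$ with $\beta b^{d-2}\ge1$ and every finite set $S$ of $b$-cubes,*
$$\mu^0_\Lambda\Big(\exp\Big(c_0b^{d-2}\sum_{B\in S}X_B(\phi)\Big)\Big)\le C^{|S|}.\tag{2.1}$$

Rigidity at high temperature goes back to Göpfert and Mack [GM]. We prove the form we need by comparison with a solvable model.

By (P), $g$ is even. Integrating the kernel against $\cos2\pi nu\cos2\pi nv$ gives $\hat g(0)\hat g(n)$, so $0\le\hat g(n)\le\hat g(0)$. Let $\nu_\Lambda$ be the Gaussian measure with $g=1$. For a vector $f$, a Gaussian shift gives
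$$\mu^0_\Lambda(e^{(f,\phi)})=\nu_\Lambda(e^{(f,\phi)})\,\frac{\nu_\Lambda(\prod_x g(\phi_x+h_x))}{\nu_\Lambda(\prod_x g(\phi_x))}\le\nu_\Lambda(e^{(f,\phi)}),\tag{2.2}$$
where $h$ is the covariance applied to $f$. The inequality follows by Fourier expansion of $g$, as in [FP]. In particular $\phi_x$ has uniform Gaussian tails under $\mu^0_\Lambda$.

The next lemma is Ginibre's duplication argument [G]; for lattice Gaussians see [RS].

**Lemma 2.1:** *Let $\rho$ be a measure on $\mathbb R^N$ that is a product of factors $g(t)dt$ and counting measures on $\mathbb Z$. Let $\mathcal Q\ge\mathcal Q'\ge0$ be quadratic forms in $(\zeta,y)\in\mathbb R^N\times\mathbb R^{N'}$, with $\mathcal Q'(\cdot,0)$ positive definite. Put $Z_{\mathcal Q}(y)=\int e^{-\mathcal Q(\zeta,y)/2}\rho(d\zeta)$. Then*
$$Z_{\mathcal Q}(y)/Z_{\mathcal Q}(0)\le Z_{\mathcal Q'}(y)/Z_{\mathcal Q'}(0).$$

**Proof:** The form $\mathcal Q-\mathcal Q'$ is a sum of squares of linear forms $\mathcal L$. Differentiate the logarithm of the ratio along $\mathcal Q_r=\mathcal Q'+r(\mathcal Q-\mathcal Q')$. It suffices to show that
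$$\iint\big[\mathcal L(\zeta,y)^2-\mathcal L(\zeta',0)^2\big]e^{-\mathcal Q_r(\zeta,y)/2-\mathcal Q_r(\zeta',0)/2}\rho(d\zeta)\rho(d\zeta')\ge0.$$
With $u=(\zeta+\zeta')/2$ and $v=(\zeta-\zeta')/2$, the integrand is $4\Phi(u)\Phi(v)$, where $\Phi(u)=\mathcal L(u,y/2)e^{-\mathcal Q_r(u,y/2)}$. In each coordinate the measure becomes either $2g(u+v)g(u-v)\,du\,dv$ or the counting measure on $\mathbb Z^2\cup(\mathbb Z+\frac12)^2$. Both are positive semidefinite kernels, and so is their tensor product. ◇

**Lemma 2.2:** *Every $b$-cube $B$ contains a set $P_B$ with $2^{-d}b^{d-2}\le|P_B|\le b^{d-2}$ such that $\sum_{x\in P_B}(f_x-\bar f_B)^2\le C\|\nabla f\|_{2,B}^2$ for all $f$.*

**Proof:** Divide $B$ into $r$-cubes $A$ with $b^2\le r^d\le2^db^2$, and take one corner $x$ of each. Consider the nested dyadic cubes between $\{x\}$ and $A$. By Poincaré's inequality, the means over those of sides $2^i$ and $2^{i+1}$ differ by at most $C2^{-i(d-2)/2}\|\nabla f\|_{2,A}$. Since $d\ge3$, we get $|f_x-\bar f_A|\le C\|\nabla f\|_{2,A}$. Finally,
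$$\sum_A(\bar f_A-\bar f_B)^2\le r^{-d}\sum_B(f-\bar f_B)^2\le C\|\nabla f\|^2_{2,B}.\qquad\diamond$$

**Proof of Proposition 1:** By Cauchy–Schwarz we may treat the two parts of $X_B$ separately.

The form $\mathcal R=b^{d-2}\sum_{B\in S}\sum_{B'\sim B}(\bar\phi_B-\bar\phi_{B'})^2$ has rank at most $2d|S|$ and is at most $C\|\nabla\phi\|_2^2$. Writing $e^{c\mathcal R}$ as a Gaussian average of exponentials and using (2.2), we get $\mu^0_\Lambda(e^{c\mathcal R})\le\nu_\Lambda(e^{c\mathcal R})\le C^{|S|}$ for small $c$.

For the other part let $\lambda=\beta b^{d-2}$, and let $\Lambda'$ be a box containing $\Lambda$ and all cubes of $S$. Apply Lemma 2.1 to $\zeta=(\phi,k)\in\mathbb R^{\Lambda'}\times\mathbb Z^S$ and $y\in\mathbb R^S$, with
$$\begin{aligned}\mathcal Q&=\beta\|\nabla\phi\|_2^2+\lambda\sum_{B\in S}(\bar\phi_B-k_B-y_B)^2+M\sum_{x\in\Lambda'\setminus\Lambda}\phi_x^2+\epsilon\mathcal R',\\ \mathcal Q'&=c_1\beta\sum_{B\in S}\sum_{x\in P_B}(\phi_x-k_B-y_B)^2+\epsilon\mathcal R'.\end{aligned}$$
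Here $\mathcal R'=\sum_Bk_B^2+\sum_{x\notin\bigcup P_B}\phi_x^2$. Lemma 2.2 gives $\mathcal Q\ge\mathcal Q'$ for small $c_1=c_1(d)$.

By periodicity, the ratio for $\mathcal Q'$ is exactly $\prod_B(\tilde g(y_B)/\tilde g(0))^{|P_B|}$, where
$$\tilde g(y)=\int e^{-c_1\beta(t-y)^2/2}g(t)\,dt=\text{const}\cdot\sum_n\hat g(n)e^{-2\pi^2n^2/(c_1\beta)}\cos2\pi ny.$$
Since $0\le\hat g(n)\le\hat g(0)$ and $z\ge z_0$, we have $\tilde g(y)/\tilde g(0)\le1-c\langle y\rangle^2$. Let $\epsilon\downarrow0$ and then $M\uparrow\infty$. As $g_\lambda\le C$ for $\lambda\ge1$, we obtain, with some $0<c_2\le1$,
$$\mu^0_\Lambda\Big(\prod_{B\in S}g_\lambda(\bar\phi_B-y_B)\Big)\le C^{|S|}\prod_{B\in S}e^{-c_2\lambda\langle y_B\rangle^2}.$$
Multiply by $\prod_B\sqrt\lambda\,e^{c_2\lambda\langle y_B\rangle^2/2}$ and integrate over $[0,1]^S$. The right side stays below $C^{|S|}$. On the left, each factor becomes
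$$\sqrt\lambda\int_{\mathbb R}e^{-\lambda(\bar\phi_B-y)^2/2+c_2\lambda\langle y\rangle^2/2}dy\ge c\,e^{c_2\lambda\langle\bar\phi_B\rangle^2/4},$$
as one sees by keeping only $|y-\bar\phi_B|\le\lambda^{-1/2}$. ◇

## III. The joint distribution of the two interfaces

We use Knothe's coupling [Kn]. Order $\Lambda$ lexicographically and take independent uniform variables $t_x\in(0,1)$. Let $\phi_x$ be the $t_x$-quantile of its conditional law under $\mu^\omega_\Lambda$, given the earlier coordinates. Define $\phi'_x$ in the same way from $\mu^0_\Lambda$, with the same $t_x$. Call the joint law $\pi^\omega$ and the two densities $p,p'$.

The following lemma is a version of the transport proofs of the Prékopa–Leindler and four functions theorems; compare [GRST], [MMR].

**Lemma 3.1:** *Let $W_x:\mathbb R\to\mathbb R$ be nondecreasing and $1$-Lipschitz, and put $w_x=W_x(\psi_x)$. For measurable $\Phi,\Phi'\ge0$ on $\mathbb R^\Lambda$,*
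$$\pi^\omega\left(\sqrt{\frac{\Phi(\phi-w)\,\Phi'(\phi'+w)}{p(\phi)\,p'(\phi')}}\right)\le\sqrt{\int\Phi\int\Phi'}.$$

**Proof:** Suppose first that there is one site. The quantile functions $X,Y$ are locally absolutely continuous, with $\dot X=1/p(X)$ and $\dot Y=1/p'(Y)$. Put $\tilde X=X-W(X-Y)$ and $\tilde Y=Y+W(X-Y)$. For almost every $t$ there is $\theta\in[0,1]$ with
$$\dot{\tilde X}=(1-\theta)\dot X+\theta\dot Y,\qquad\dot{\tilde Y}=\theta\dot X+(1-\theta)\dot Y.$$
Hence $\tilde X$ and $\tilde Y$ increase, and $\dot{\tilde X}\dot{\tilde Y}\ge\dot X\dot Y$. Cauchy–Schwarz and a change of variables give the claim.

In general, apply this to the integral over the last $t_x$. It replaces $\Phi,\Phi',p,p'$ by their marginals on the other sites, and we conclude by induction. ◇

For $\tau:\mathbb Z^d\to\mathbb Z$ and $D\subset\Lambda$, let $Z_D(\tau)$ be the partition function of (1.1) with $U_x$ replaced by $U_x(\cdot+\tau_x)$ on $\Lambda\setminus D$ and by $0$ on $D$. Write $Z(\tau)=Z_\emptyset(\tau)$ and $Z=Z(0)$. By (D) these are almost surely finite. Products $(\xi,\cdot)$ are sums over $\Lambda$.

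**Proposition 2:** *In Lemma 3.1, assume also that $W_x(t)\in\mathbb Z\cup(t+\mathbb Z)$ for all $t$, and that $W_x\equiv\tau_x$ for $x\in\Lambda\setminus D$. Extend $w$ by zero and put $\mathcal E_e=\nabla_ew\,(\nabla_ew-\nabla_e\psi)$. Then, for every measurable $F$,*
$$\pi^\omega\Big(\exp\tfrac12\Big[-\beta\sum_e\mathcal E_e+F(\phi'+w)+\sum_{x\in D}U_x(\phi_x)+(\xi,w)\Big]\Big)\le\Big(\frac{Z_D(\tau)}Z\,\mu^0_\Lambda(e^F)\Big)^{1/2}.$$

**Proof:** Take for $\Phi$ the Boltzmann weight defining $Z_D(\tau)$, and for $\Phi'$ the weight without disorder multiplied by $e^F$. Modulo $1$, the values $\phi_x-w_x$ and $\phi'_x+w_x$ are $\phi_x$ and $\phi'_x$ in some order. So the terms in $V$ cancel. The terms in $U_x$ cancel outside $D$. The gradient energy changes by $\beta\sum_e\mathcal E_e$. ◇

## IV. Contours for the difference

This chapter is deterministic, apart from (4.5) and some auxiliary randomization. Let $\ell$ be a large power of $8$, and set
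$$\Theta=\ell^{d-9/8},\qquad\alpha=\frac1{8d},\qquad L=(\log\ell)^2,\qquad b_2=\ell^{1/3}.$$
Let $b_1$ be the power of $2$ in $[L^2,2L^2)$. Note that $\Theta^{1/(d-1)}\le\ell^{1-\alpha}$. The symbol $\lesssim$ denotes an inequality up to a factor $C(\log\ell)^C$.

Split the identity function into unit layers:
$$t=\sum_{j\in\mathbb Z}u_j(t),\qquad u_j(t)=\min\{1,(t-j)^+\}-1_{j<0}.$$
Put
$$\Delta_e=(|\nabla_e\psi|-1)^+,\qquad\hat X_B=\max\Big\{X_B(\psi),\ \sup_jX_B(u_j(\psi))\Big\}.$$
For $v\in\mathbb Z^d$ let $Q_v=\ell v+\{0,\dots,\ell-1\}^d$. Let $Q_v^*$ be the union of the $Q_{v'}$ with $|v'-v|_\infty\le1$. Define
$$G_v=\sum_{e\subset Q_v^*}\Delta_e^2+\sum_{i=1,2}\ \sum_{b_i\text{-cubes }B\subset Q_v^*}\big(b_i^{d-2}\hat X_B-16L\big)^+.$$
Call $v$ **good** if $G_v\le\Theta$, and **bad** otherwise. The **label** $k_v$ is the integer nearest to $\bar\psi_{Q_v}$, with ties rounded down.

**Lemma 4.1:** *If $v$ is good, then*
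$$\sum_{Q_v^*}|\psi-k_v|\lesssim\ell^{1-\alpha}\Theta,\qquad\sum_{Q_v^*}(\psi-k_v)^2\lesssim\ell^{2-2\alpha}\Theta,\tag{4.1}$$
*and $k_{v'}=k_v$ whenever $|v'-v|_\infty\le1$.*

**Proof:** All sums are inside $Q_v^*$.

*Step 1: the scale $b_1$.* Mark a $b_1$-cube $B$ if $\hat X_B>1/100$. For a marked cube, $b_1^{d-2}\hat X_B-16L\ge\hat X_B$. So the $\hat X_B$ of marked cubes sum to at most $\Theta$, and there are at most $100\Theta$ marked cubes.

Let $f$ be $\psi$ or one of the $u_j(\psi)$. Write the integer nearest to $\bar f_B$ as $k(f)+h_B$, where the integer $k(f)$ is chosen so that $0$ is a median of $h$. For $B'\sim B$ we have $h_{B'}=h_B$ if $B$ is unmarked, and $|h_{B'}-h_B|\le11\hat X_B^{1/2}$ otherwise. Hence $\|\nabla h\|_1\le\|\nabla h\|_2^2\le C\Theta$. Since $h$ is integer valued, (1.6) gives
$$|\operatorname{supp}h|\le\|h\|_1\le C\Theta^{d/(d-1)}\le C\ell^{1-\alpha}\Theta.$$
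This is less than half the number of $b_1$-cubes, so (1.6) also applies to $h^2$. With Hölder's inequality it gives $\|h\|_2^2\le C|\operatorname{supp}h|^{1/d}\|h\|_2\|\nabla h\|_2$. Thus $\|h\|_2^2\le C\ell^{2-2\alpha}\Theta$.

*Step 2: large heights.* Take $f=\psi$, $k_*=k(\psi)$ and $T=db_1+1$. For $x\in B$,
$$|\psi_x-k_*|\le T+|h_B|+\sum_{e\subset B}\Delta_e.$$
Using $\sum_e\Delta_e\le C(\ell^d\Theta)^{1/2}$ and $\ell^d=\ell^{9/8}\Theta$, we find
$$\sum(|\psi-k_*|-T)^+\lesssim\ell^{1-\alpha}\Theta,\qquad\sum(\psi-k_*)^2\lesssim\ell^{2-2\alpha}\Theta.\tag{4.2}$$

*Step 3: a single layer.* Take $f=u_j(\psi)$. It has values in a unit interval, and $k(f)$ can be taken to be an endpoint. Call a $b_2$-cube $A$ regular if at least nine tenths of its $b_1$-cubes are unmarked and have $h_B=0$. By Step 1 the other $b_2$-cubes have total volume $\lesssim\ell^{1-\alpha}\Theta$.

If $A$ is regular, then $|\bar f_A-k(f)|\le1/5$. Therefore
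$$\sum_A|f-k(f)|=|A|\langle\bar f_A\rangle\le|A|\hat X_A^{1/2}.$$
Since $v$ is good, the average of $\hat X_A$ over all $b_2$-cubes is at most $16Lb_2^{2-d}+\Theta b_2^2\ell^{-d}\lesssim\ell^{-1/3}$. Hence
$$\sum|f-k(f)|\lesssim\ell^{1-\alpha}\Theta+\ell^{d-1/6}\lesssim\ell^{1-\alpha}\Theta.$$

*Step 4: conclusion.* The truncation of $\psi$ to $[k_*-T,k_*+T]$ is an integer constant plus a sum of $2T$ layers. By Step 3 and (4.2), both bounds in (4.1) hold with some integer $k\in[k_*-T,k_*+T]$ in place of $k_v$. As $\ell\Theta=\ell^{d-1/8}$, this integer is the label of each $Q_{v'}\subset Q_v^*$. ◇

There are finitely many bad vertices. Link two of them if their $\infty$-distance is at most $3$, and call the resulting components **contours**. By Lemma 4.1, $\nabla k$ vanishes except on edges with both ends bad.

The bad vertices of a plaquette belong to one contour. So the restriction of $\nabla k$ to a contour $\gamma$ has zero circulation around every plaquette. It is therefore the gradient of an integer function $k^\gamma$ that vanishes outside the smallest box containing $\gamma$. We have $k=\sum_\gamma k^\gamma$.

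Let $\Gamma$ be the union of the contours whose box contains $0$. Put
$$\hat k=\sum_{\gamma\subset\Gamma}k^\gamma,\qquad n=\Big\lfloor\Theta^{-1}\sum_{v\in\Gamma}G_v\Big\rfloor\ge|\Gamma|.$$
We also regard $\hat k$ as a function of sites, constant on each $Q_v$. Let $K_r$ be the union of the $Q_v$ with $v$ at $\infty$-distance at most $r$ from $\Gamma$.

**Lemma 4.2:** *(i) Vertices at distance $1$, $2$ or $3$ from $\Gamma$ are good, and $\hat k=k$ on $K_3\cup Q_0$. If $v\notin\Gamma$ and $Q_v\not\subset\Lambda$, then $\hat k_v=0$.*

*(ii) With $\hat k$ regarded as a function of sites,*
$$\sum_{K_3}(\psi-\hat k)^2\le C\ell^4\Theta n,\qquad\|\nabla\hat k\|_2^2\le C\ell^3\Theta n,\qquad\max_{Q_0}\psi^2\le\ell^{d+4}(n+1).$$

*(iii) If $n\ge1$, then $\Gamma\cup\{0\}$ lies in a connected set of at most $Cn$ vertices. At most $e^{Cn\log\ell}$ pairs $(\Gamma,\hat k)$ occur for a given $n$.*

**Proof:** (i) The first claim holds by the definition of contours. Let $\gamma\subset\Gamma$ and $\gamma'\not\subset\Gamma$. Then $k^{\gamma'}_0=0$, and $k^{\gamma'}$ is constant on the $3$-neighbourhood of $\gamma$. If this constant were nonzero, the box of $\gamma'$ would contain that of $\gamma$, and hence $0$. This proves the second claim.

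For the third, recall that $\Lambda$ is a box. So there is a coordinate ray from $v$ on which all later cubes miss $\Lambda$. The gradient of $\hat k$ vanishes on the first edge because $v\notin\Gamma$, and on the others because $k=0$ there.

(ii) Poincaré's inequality gives, for every $v$,
$$\sum_{Q_v^*}(\psi-k_v)^2\le C\ell^2(\ell^d+G_v)\le C\ell^4\max\{G_v,\Theta\}.\tag{4.3}$$
This proves the first bound. For adjacent $v,v'$, the left side of (4.3) is at least $\ell^d(k_v-k_{v'})^2/4$, which proves the second. For the third, use (4.3) at $v=0$, where either $0$ is good or $0\in\Gamma$. Combine it with $\hat k_0^2\le C\|\nabla\hat k\|_2^2$, which holds because $\mathbb Z^d$ is transient.

(iii) Each $\gamma\subset\Gamma$ lies within distance $C|\gamma|$ of $0$, which gives the connected set. So there are at most $e^{Cn}$ choices of $\Gamma$. The gradient of $\hat k$ is given by at most $dn$ integers of size at most $\ell^C n$ in total. ◇

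We now define the transfer. Fix a triple $(\Gamma,\hat k,n)$ with $n\ge1$ that occurs for some configuration. Let $s_j$, $j\in\mathbb Z$, be independent and uniform on $(0,1)$, with expectation $E_s$. Put $\chi_x=\frac12(1-\operatorname{dist}_\infty(x,K_2)/\ell)^+$ and
$$\tau_x=\sum_ju_j(\hat k_x)1_{s_j\le1/2},\qquad W_x(t)=\tau_x+\sum_j\big(u_j(t)-u_j(\hat k_x)\big)1_{s_j\le\chi_x}.\tag{4.4}$$
For each $s$, these functions satisfy the hypotheses of Proposition 2 with $D=K_3\cap\Lambda$. By Lemma 4.2(i), $W_x(0)=0$ for $x\notin\Lambda$. So $w_x=W_x(\psi_x)$ holds on all of $\mathbb Z^d$. Also $|w-\tau|\le|\psi-\hat k|$ and $|\nabla\tau|\le|\nabla\hat k|$.

We choose
$$F(f)=\frac{c_0}2\sum_{i=1,2}\ \sum_{b_i\text{-cubes }B\subset K_1}\big(b_i^{d-2}X_B(f)-L\big)^+.$$
Use Cauchy–Schwarz to separate the two scales, apply $e^{t^+}\le1+e^t$, and expand the product. Proposition 1 then gives
$$\mu^0_\Lambda(e^F)\le(1+Ce^{-c_0L})^{|K_1|}\le2^n.\tag{4.5}$$

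**Lemma 4.3:** *If $\psi$ produces the triple $(\Gamma,\hat k,n)$, then*
$$\mathcal G:=F(\phi')+E_s\Big[F(\phi'+w)-\beta\sum_e\mathcal E_e\Big]\ge c\,\Theta n.$$

**Proof:** *The gain.* On $K_2$ we have $w=\sum_j\epsilon_ju_j(\psi)$, where $\epsilon_j=1_{s_j\le1/2}$ are fair coins. For an edge in $K_2$, the numbers $\nabla_eu_j(\psi)$ have a common sign, have size at most $1$, and sum to $\nabla_e\psi$. Therefore
$$E_s\mathcal E_e=-\tfrac14\Big[(\nabla_e\psi)^2-\sum_j(\nabla_eu_j(\psi))^2\Big]\le-\tfrac14\Delta_e^2.$$
Flipping all the coins replaces $w$ by $\psi-w$. Flipping the $j$-th coin changes $w$ by $\pm u_j(\psi)$. Hence $E_sX_B(w)\ge\hat X_B/4$ for $B\subset K_1$.

Since $X_B(\phi')+X_B(\phi'+w)\ge X_B(w)/2$, convexity gives
$$F(\phi')+E_sF(\phi'+w)\ge\frac{c_0}{16}\sum_{i=1,2}\sum_{B\subset K_1}\big(b_i^{d-2}\hat X_B-16L\big)^+.$$
The $Q_v^*$ overlap boundedly. So these terms together contribute at least $c\sum_{v\in\Gamma}G_v\ge c\Theta n$.

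*The cost of stopping.* Let $e=xy$ be an edge not contained in $K_2$, with $\delta=\chi_x-\chi_y\ge0$. Then $\hat k_x=\hat k_y$, and $w_x-w_y=A_1+A_2$ with
$$A_1=\sum_j\big(u_j(\psi_x)-u_j(\psi_y)\big)1_{s_j\le\chi_y},\qquad A_2=\sum_j\big(u_j(\psi_x)-u_j(\hat k_x)\big)1_{\chi_y<s_j\le\chi_x}.$$
As $A_1$ lies between $0$ and $\psi_x-\psi_y$, we have $\mathcal E_e\le|A_2||\nabla_e\psi|+A_2^2$.

Put $r_x=|\psi_x-\hat k_x|$. Then $E_s|A_2|=\delta r_x$ and $E_sA_2^2\le\delta r_x+\delta^2r_x^2$. So
$$E_s\mathcal E_e\le\delta r_x(2+\Delta_e)+\delta^2r_x^2.$$
Here $\delta\le1/\ell$, and $\delta=0$ unless $x\in K_3\setminus K_1$. That set consists of at most $7^dn$ good cubes, on which $\hat k=k$. By (4.1) and Cauchy–Schwarz, each of them contributes $\lesssim\ell^{-\alpha}\Theta$. For large $\ell$ this is absorbed by the gain. ◇

## V. Shifting the disorder

For an integer $N\ge1$, let $\mathcal T_N$ be the set of finitely supported $\tau:\mathbb Z^d\to\mathbb Z$ with the following two properties. First, $\|\nabla\tau\|_2^2\le N$. Second, some connected set of at most $N$ sites contains $0$ and all edges on which $\nabla\tau\ne0$.

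**Proposition 3:** *If $\sigma\le1$ and $\lambda\ge1$, then*
$$\mathbb P\Big(\sup_{\tau\in\mathcal T_N}\Big[\Big|\log\frac{Z(\tau)}Z\Big|+|(\xi,\tau)|\Big]>C\lambda\sigma N\Big)\le Ce^{-\lambda N^{1/4}}.$$

The argument is the coarse graining of Fisher, Fröhlich and Spencer [FFS], applied to free energies as in [DZ] and to integer shifts as in [BGP]. We give the details, because our disorder is unbounded.

**Proof:** *Concentration.* Suppose $\tau$ and $\tau'$ differ on at most $m$ sites. We claim that
$$\mathbb P\Big(\Big|\log\frac{Z(\tau)}{Z(\tau')}\Big|>C\sigma(\sqrt{my}+y)\Big)\le4e^{-y}.\tag{5.1}$$
Condition on $\xi$ and on the $U_x$ at the other sites. By (D), $\log Z(\tau)$ and $\log Z(\tau')$ then have the same law.

Deleting $U_x$ changes $\log Z(\tau)$ by $\pm Y$, where $Y=\log\nu(e^{-U_x(\phi_x+\tau_x)})$ and the probability measure $\nu$ does not depend on $U_x$. By Jensen's inequality, the average of $e^{|Y|/\sigma}$ over $U_x$ is at most $2$. Reveal the remaining $U_x$ one at a time. The martingale increments $M_x$ then satisfy $\mathbb E(e^{|M_x|/\sigma}\mid\text{past})\le4$. Bernstein's inequality gives (5.1).

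*Coarse graining.* Let $\tau^i$ be equal, on each $2^i$-cube, to the lower median of $\tau$ on that cube. Put $f_i=\tau^i-\tau^{i+1}$, so that $\tau^i=\sum_{i'\ge i}f_{i'}$.

Let $A$ be a $2^i$-cube with parent $\hat A$. On at least half of $A$ we have $|\tau-\tau^{i+1}|\ge|f_i(A)|$. So (1.6) and Hölder's inequality give $|f_i(A)|\le C2^{-i(d-1)}\|\nabla\tau\|_{1,\hat A}$. Consequently, for a suitable $C_1$,
$$\sum_A|f_i(A)|\le m_i:=C_1N2^{-i(d-1)},\qquad\sum_Af_i(A)^2\le2^im_i.\tag{5.2}$$

The parents of the cubes with $f_i(A)\ne0$ are all visited by a walk of length at most $2N$ from $0$. Consider signed sums of at most $m$ indicators of such cubes, where $1\le m\le C_1N$. List the cubes in the order of the walk and record the successive displacements. In units of $2^i$ their total length is at most $CN$. So the number of such sums, over all walks, is at most
$$\exp\big(Cm\log(2C_1N/m)\big).\tag{5.3}$$

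*The free energy.* Put $y=2\lambda N^{1/4}$. By (5.2), $f_i=0$ unless $4^i\le C_1N$. By (5.3), there are at most $\exp(CN(i+1)4^{-i})$ pairs $(\tau^i,\tau^{i+1})$. The members of a pair differ on at most $C_1N2^i$ sites.

Apply (5.1) with $y_i=CN(i+1)4^{-i}+y$. Outside an event of probability $C\log(2N)e^{-y}$, all $\tau\in\mathcal T_N$ satisfy
$$\Big|\log\frac{Z(\tau)}Z\Big|\le C\sigma\sum_{i:\,4^i\le C_1N}\big(\sqrt{2^iNy_i}+y_i\big)\le C\lambda\sigma N.$$

*The field.* Expand $f_i=\sum_{r\ge0}2^rf_{i,r}$ in binary digits, each carrying the sign of $f_i$. By (5.2), $f_{i,r}$ is a signed sum of at most $m_{i,r}=m_i2^{-r}\min\{1,2^{i-r}\}$ indicators of cubes. By (5.3), it has at most $\exp(Cm_{i,r}(1+i+r))$ possible values.

For each value, $2^r(\xi,f_{i,r})$ is sub-Gaussian with variance parameter $C\sigma^2\Sigma_{i,r}$, where
$$\Sigma_{i,r}=4^r2^{id}m_{i,r}=C_1N2^{i+\min\{i,r\}}.$$
Only pairs with $m_{i,r}\ge1$ occur, and these have $2^{2i+r}\le C_1N$. So there are at most $C\log^2(2N)$ of them, and each has $\Sigma_{i,r}\le CN^{5/3}$. Moreover $\sqrt{\Sigma_{i,r}m_{i,r}}\le C_1N2^{-i/2}\min\{1,2^{i-r}\}$.

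Outside an event of probability $C\log^2(2N)e^{-y}$ we therefore have
$$|(\xi,\tau)|\le C\sigma\sum_{i,r}\Big(\sqrt{\Sigma_{i,r}m_{i,r}(1+i+r)}+\sqrt{\Sigma_{i,r}y}\Big)\le C\lambda\sigma N.\qquad\diamond$$

## VI. Proof of the theorems

**Proof of Theorem 2:** We use the coupling of Chapter III. After a translation, $Q=Q_0$.

Fix $n\ge1$ and put $N=\lceil\ell^4\Theta n\rceil$. By Lemma 4.2, every $\tau$ given by (4.4) with this $n$ belongs to $\mathcal T_N$. Apply Proposition 3 with $\lambda=2\ell$, and use $\sigma\le\ell^{-6}$. We obtain an event $\Omega_n$, with $\mathbb P(\Omega_n^c)\le Ce^{-2\ell n^{1/4}}$, on which all these $\tau$ satisfy
$$|\log(Z(\tau)/Z)|+|(\xi,\tau)|\le C\Theta n/\ell.\tag{6.1}$$

Now fix a triple $(\Gamma,\hat k,n)$ and set
$$J=E_s\Big[-\beta\sum_e\mathcal E_e+F(\phi'+w)+\sum_DU_x(\phi_x)+(\xi,w)-\log\frac{Z_D(\tau)}Z\Big].$$
Proposition 2, (4.5) and Jensen's inequality in $s$ give $\mathbf E\,e^{J/2}\le2^n$.

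Consider the sum of error terms
$$R=F(\phi')+\sum_D|U_x(\phi_x)|+E_s\Big|\log\frac{Z_D(\tau)}{Z(\tau)}\Big|+\sum_D\frac{\xi_x^2}\sigma=:R_1+R_2+R_3+R_4.$$
We claim that $\mathbf E\,e^{R_i}\le2^n$ for each $i$. Note that $3\sigma|D|\le n$. The claim for $R_1$ is (4.5), and for $R_4$ it follows from (D).

For $R_2$, let $\nu$ be the Gibbs measure with $(U_x)_{x\in D}$ deleted. Then
$$\mu^\omega_\Lambda(e^{R_2})\le\nu(e^{2R_2})\,\nu(e^{R_2})\le\nu(e^{3R_2}).$$
Since $\nu$ is independent of the deleted variables, the expectation is at most $2^{3\sigma|D|}$.

For $R_3$, let $\nu'$ be the measure with partition function $Z_D(\tau)$. The exponential of $|\log(Z_D(\tau)/Z(\tau))|$ is at most $\nu'(\exp\sum_D|U_x(\phi_x+\tau_x)|)$, and we conclude in the same way, using Jensen's inequality in $s$. Hölder's inequality now gives $\mathbf E\,e^{R/4}\le2^n$, and hence $\mathbf E\,e^{(J+R)/8}\le2^n$.

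Next,
$$|(\xi,w-\tau)|\le R_4+\sigma\sum_D(\psi-\hat k)^2.$$
Suppose that $\Omega_n$ occurs and that $\psi$ produces the chosen triple. Then Lemma 4.3, Lemma 4.2(ii) and (6.1) yield
$$J+R\ge\mathcal G-C\sigma\ell^4\Theta n-C\Theta n/\ell\ge c\,\Theta n.$$
This event therefore has probability at most $2^ne^{-c\Theta n}$. Summing over the triples by Lemma 4.2(iii), we obtain for $\ell\ge\ell_0$
$$\mathbf P\big(n(\psi)=n\big)\le e^{Cn\log\ell-c\Theta n}+Ce^{-2\ell n^{1/4}}\le Ce^{-2\ell n^{1/4}}.$$

The first bound in (1.5) follows from Lemma 4.2(ii). If $n(\psi)=0$, then $0$ is good and $k_0=0$. So the second bound follows from Lemma 4.1. ◇

**Proof of Theorem 1:** Take $\ell_0$ to be a power of $8$ and $\sigma_0=\ell_0^{-d-3}$. Theorem 2 with $\ell=\ell_0$ gives $\mathbf P(|\psi_x|\ge t)\le Ce^{-c\sqrt t}$. Together with (2.2) this proves (a).

For (b) we use Komlós' theorem [Ko], as Cotar and Külske did for gradient measures [CK]. It states that an $L^1$-bounded sequence has a subsequence all of whose further subsequences converge almost surely in the Cesàro sense. Apply it, with a diagonal argument, to $\bar\mu_N^\omega(f)$. Here $f$ runs over the functions $\phi_x^2$ and a countable convergence-determining family of bounded continuous functions. Almost surely the Cesàro means are then tight and converge to some $\mu^\omega$.

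Each $\bar\mu^\omega_N$ satisfies the DLR equations inside $\Lambda_N$, and the specification is continuous in the boundary heights. Hence $\mu^\omega$ is a Gibbs measure. The measures $\bar\mu_N^\omega$ are covariant under a unit translation up to $O(1/N)$ in total variation, so $\mu^\omega$ is covariant. The bound (1.2) passes to the limit.

Now let $\ell$ be the largest power of $8$ with $\sigma\le\ell^{-d-3}$. By (1.5), the average of $\mathbf E|\psi_x|$ over any cube of side $\ell$ is at most $C\ell^{-1/8}$. Since $\mathbf E\psi_x^4\le C$, Hölder's inequality bounds the average of $\mathbf E\psi_x^2$ by $C\ell^{-1/12}\le C\sigma^{2\kappa}$.

The law of $\phi_0$ under $\mathbb E\bar\mu_N^\omega$ is the average, over $x\in\Lambda_N$, of the laws of $\phi_x$ under $\mathbb E\mu^\omega_{\Lambda_{2N}}$. Also $\mathbf E\phi'_x=0$ and $\mathbf E(\phi'_x)^2\le v_0$. Tiling $\Lambda_N$ by cubes of side $\ell$ gives (1.3) for $\bar\mu^\omega_N$, up to an error that vanishes as $N\to\infty$. By (1.2) the moments converge. ◇

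**Proof of Corollary 1:** Put $\beta=q(m^*)^2$ and $a=(m^*)^2$. In the variable $t=m_x/m^*$, the potential (1.4) is $-\log g_a+U_x$, where
$$U_x(t)=-\log\sum_lp_l(t)e^{Y_l(t)},\qquad p_l(t)=\frac{e^{-a(t-l)^2/2}}{g_a(t)},$$
$$Y_l(t)=\eta_x(l)+a\,d_x(l)(t-l)-\tfrac a2d_x(l)^2.$$
These functions are stationary under integer shifts. They are locally bounded, because $|\eta_x(l)|+d_x(l)^2=O(\log|l|)$ almost surely.

Choose $\delta=\delta(a)>0$ with $\sup_t\sum_lp_l(t)e^{\delta(t-l)^2}\le\sqrt2$. If $\sigma=C(a)\sqrt\varepsilon\le1$ with $C(a)$ large, Young's inequality gives
$$|Y_l(t)|/\sigma\le\delta(t-l)^2+\big(|\eta_x(l)|+d_x(l)^2\big)/(2\varepsilon).$$
By Jensen's inequality, $\mathbb E\,e^{|U_x(t)|/\sigma}\le\sum_lp_l(t)\,\mathbb E\,e^{|Y_l(t)|/\sigma}\le2$. So (D) holds with $\xi=0$. ◇

**Proof of Corollary 2:** Apply Theorem 1 with $g=g_a$ and let $a\to\infty$. For large $a$ we have $z\ge1/2$, so the constants do not depend on $a$. Almost surely $|\eta_x(l)|=O(\log|l|)$, so in a fixed box the measures converge weakly to the integer-valued one. This gives (1.2). The Gibbs measure is constructed as in the proof of Theorem 1. ◇

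## References

[BGP] M. Bassan, S. Gilboa, R. Peled, Non-constant ground configurations in the disordered ferromagnet, arXiv:2309.06437.

[BIV] T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, J. Math. Phys. **41** (2000).

[BL] B. Bollobás, I. Leader, Edge-isoperimetric inequalities in the grid, Combinatorica **11** (1991).

[BoK] A. Bovier, C. Külske, A rigorous renormalization group method for interfaces in random media, Rev. Math. Phys. **6** (1994).

[CK] C. Cotar, C. Külske, Existence of random gradient states, Ann. Appl. Probab. **22** (2012).

[DHP] P. Dario, M. Harel, R. Peled, Random-field random surfaces, Probab. Theory Relat. Fields **186** (2023).

[DLX] J. Ding, Y. Liu, A. Xia, Long range order for three-dimensional random field Ising model throughout the entire low temperature regime, arXiv:2209.13998.

[DZ] J. Ding, Z. Zhuang, Long range order for random field Ising and Potts models, arXiv:2110.04531.

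[EN] T. Emig, T. Nattermann, Roughening transition of interfaces in disordered systems, arXiv:cond-mat/9804268.

[FFS] D. Fisher, J. Fröhlich, T. Spencer, The Ising model in a random magnetic field, J. Stat. Phys. **34** (1984).

[FP] J. Fröhlich, Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Comm. Math. Phys. **59** (1978).

[G] J. Ginibre, General formulation of Griffiths' inequalities, Comm. Math. Phys. **16** (1970).

[GM] M. Göpfert, G. Mack, Proof of confinement of static quarks in 3-dimensional U(1) lattice gauge theory for all values of the coupling constant, Comm. Math. Phys. **82** (1982).

[GRST] N. Gozlan, C. Roberto, P.-M. Samson, P. Tetali, Transport proofs of some discrete variants of the Prékopa–Leindler inequality, arXiv:1905.04038.

[K] C. Külske, Stability for a continuous SOS-interface model in a randomly perturbed periodic potential, arXiv preprint (December 1998).

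[Kn] H. Knothe, Contributions to the theory of convex bodies, Michigan Math. J. **4** (1957).

[Ko] J. Komlós, A generalization of a problem of Steinhaus, Acta Math. Acad. Sci. Hungar. **18** (1967).

[MMR] M. Madiman, J. Melbourne, C. Roberto, Four function theorems through optimal transport and entropic analogs, arXiv:2512.19003.

[RS] O. Regev, N. Stephens-Davidowitz, An inequality for Gaussians on lattices, SIAM J. Discrete Math. **31** (2017).

[Sh] S. Sheffield, Random surfaces, Astérisque **304** (2005).
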